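# Spectral statistics of chaotic quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the levels of a typical quantum graph on an expander of large degree have random matrix statistics. The expander and its bond lengths are deterministic, and the degree may grow arbitrarily slowly with the size. For vertex scattering matrices outside a set of vanishing measure, each energy-averaged correlation function tends to that of the Gaussian Unitary Ensemble, or of the Gaussian Orthogonal Ensemble under time-reversal invariance. The distance to the circular ensembles is bounded explicitly and uniformly in the size of the graph. We also construct graphs with no random ingredient for which non-commensurability of the lengths alone gives the same limits.

## 1. Generalities

### 1.1 Trace formula for graphs

Let $G$ be a finite connected graph without loops. Multiple edges are allowed. Write $q_v$ for the degree of a vertex $v$, and put $q=\min_v q_v\ge3$.

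Each edge gives two directed **bonds**, so there are $B=\sum_vq_v$ bonds. A bond $b$ runs from $b^-$ to $b^+$, and $\hat b$ is its reverse. The lengths $L_b=L_{\hat b}\in[1,L_{\max}]$ form a diagonal matrix $L$. The constant $L_{\max}$ is fixed throughout.

On $\mathbb C^B$, let $J$ reverse the bonds and let $\Pi_v$ project on the bonds leaving $v$. Each vertex carries a unitary **scattering matrix** $\sigma_v$ on the range of $\Pi_v$. With $\sigma=\bigoplus_v\sigma_v$, put
$$U(k)=e^{ikL/2}\sigma Je^{ikL/2}=\sigma(k)J,\qquad \sigma(k)=e^{ikL/2}\sigma e^{ikL/2}.\tag{1}$$
The **levels** $k_j$ are the zeros of the **zeta function** $\det(1-U(k))$, and the eigenfunctions solve $U(k_j)\psi=\psi$. The levels form the spectrum of $-i\,d/dx$ on the bonds. If the $\sigma_v$ are also Hermitian, the squares of the positive levels are the positive eigenvalues of a self-adjoint Laplacian.

The density of levels obeys the exact **trace formula** [1]
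$$d(k)=\bar d+\frac1\pi\operatorname{Re}\sum_p\sum_{n\ge1}L_pA_p^ne^{inkL_p},\qquad \bar d=\frac{\operatorname{tr}L}{2\pi}.$$
Here $p$ is a primitive periodic orbit, $L_p$ is its length, and $A_p$ is the product of its scattering amplitudes.

The eigenphases of $U(k)$ increase with $k$. If $\Theta(k)$ is their sum, each taken in $[0,2\pi)$, the number of levels in $I=(k_1,k_2]$ is
$$\mathcal N(I)=\bar d\,|I|+\frac{\Theta(k_1)-\Theta(k_2)}{2\pi}.\tag{2}$$

We measure classical chaos by the **spectral gap** $\lambda\in(0,2]$ of the random walk on $G$. It is the largest constant for which
$$\lambda\sum_vq_v(f_v-f_0)^2\le\frac12\sum_b(f_{b^+}-f_{b^-})^2,\qquad f_0=\frac1B\sum_vq_vf_v,\tag{3}$$
holds for all real $f$. Graphs with $\lambda$ bounded below are called expanders.

### 1.2 Random matrix theory

Bohigas, Giannoni and Schmit [2] conjectured that generic chaotic systems have the local statistics of the Gaussian ensembles. These are the GOE ($\beta=1$) with time-reversal invariance and the GUE ($\beta=2$) without it.

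Following Kottos and Schanz [3], we define "generic" by the invariant measure on vertex conditions. The $\sigma_v$ are independent, and with $g_v$ Haar distributed in $U(q_v)$:

- for $\beta=2$, $\sigma_v=g_v$ belongs to the circular unitary ensemble (CUE);
- for $\beta=1$, $\sigma_v=g_vg_v^T$ belongs to the circular orthogonal ensemble (COE).

In both cases $\sigma(k)$ has the law of $\sigma$, so the spectrum is stationary in $k$.

Bogomolny [4], building on work with Keating [5], derived the GUE two-point function from non-commensurability of periodic orbit actions. He described the derivations as heuristic and left the time-reversal invariant case open. Sums over correlated orbits later gave the universal answer in both classes [6, 7]. For graphs, Tanner [8] proposed a gap criterion, and supersymmetric calculations produced the two-point function [9] and the higher correlations [10]. These arguments are not mathematical proofs; see the review [11].

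The closest rigorous result is that of Maltsev and Osman [12]. For the complete graph with CUE vertices, they obtain the variance of linear statistics in windows much wider than $B^{-1/4}$. The mean level spacing is of order $B^{-1}$.

For adjacency matrices, universality at the scale of the spacing is known for random regular graphs of fixed degree [13, 14] and for Erdős–Rényi graphs of diverging degree [15]. There the graph itself is random. The results on band matrices [16] and on the Anderson model [17] concern particular lattices, with bandwidth or disorder tied to a power of the size.

We prove the conjecture at the scale of the spacing, for all correlation functions and for both $\beta=1$ and $\beta=2$, on every sequence of graphs for which
$$\eta=\frac{\log q}{q^{1/6}\lambda^{1/2}}\longrightarrow0.\tag{4}$$
This includes complete graphs and all expanders with $q\to\infty$. No condition is placed on the number of vertices, the largest degree or the short cycles.

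Section 2 contains the precise statements. Section 3 expresses the spectrum through the scattering matrix seen from one vertex. Section 4 proves the main estimate: on any graph, an eigenfunction has nearly equal intensities at neighbouring vertices. Universality is deduced in Section 5. In Section 6 the random vertex matrices are replaced by non-commensurable lengths.

## 2. Correlation functions

The unfolded spectrum at $k$ is the configuration of points $z_j=\bar d\,(k_j-k)$. A **local statistic** $F$ is a continuous function of this configuration that depends only on the points in a fixed bounded interval and is bounded by a polynomial in their number. The main examples are
$$\sum_{j_1,\dots,j_n\ \text{distinct}}\varphi(z_{j_1},\dots,z_{j_n})\qquad\text{and}\qquad\sum_j\varphi(z_j,z_{j+1}-z_j),$$
with $\varphi$ continuous and compactly supported. They test the $n$-point correlation function and the nearest-neighbour distribution.

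Let $F_\beta$ be the mean of $F$ in the bulk limit of the GOE or GUE at unit density [18]. For a single graph, define the energy average
$$\langle F\rangle_I=\frac1{|I|}\int_IF(k)\,dk .$$
For $I=[0,\infty)$ this means the limit of the averages over $[0,K]$.

**Theorem 1.** *Let $\beta\in\{1,2\}$. Take any sequence of graphs with $\eta\to0$, any lengths in $[1,L_{\max}]$, and any intervals with $\bar d\,|I|\to\infty$, or $I=[0,\infty)$. Then for every local statistic*
$$\mathbb E\,\bigl|\langle F\rangle_I-F_\beta\bigr|\longrightarrow0 .$$

The absolute value stands inside the expectation, so the theorem describes individual graphs.

To state the rate, take the eigenphases of an $N\times N$ COE or CUE matrix, continue them $2\pi$-periodically, and rescale to unit density. We call the result the **circular process** of size $N$.

**Theorem 2.** *For every graph and every $k$, the unfolded levels $z_a$ can be labelled and coupled with a circular process $(\xi_a)$ of the same symmetry and of some size $N\ge q$, so that for all $r\ge1$ and $0<s\le1$*
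$$\mathbb P\Bigl(\sum_{a:\ \min(|z_a|,|\xi_a|)\le r}|z_a-\xi_a|\ge s\Bigr)\le\frac{Cr^2\eta}{s}.$$

Constants $C$ depend only on $L_{\max}$. We assume from now on that $q$ exceeds an absolute constant, since for smaller $q$ the bound is trivial.

## 3. Construction of the spectrum from one vertex

Relating levels to the eigenphases of a scattering matrix is an established idea [19, 20, 21]. Bourgade, Erdős, Yau and Yin [22] used equidistribution of eigenvectors to control a reduction of this type for band matrices. In our setting the reduced matrix belongs exactly to a circular ensemble.

### 3.1 Open graphs

For a non-empty vertex set $S$, put $\Pi_S=\sum_{v\in S}\Pi_v$, $q_S=\sum_{v\in S}q_v$ and $\sigma^S=(1-\Pi_S)\sigma(k)$.

At a given $k$, $\det(1-\sigma^SJ)\neq0$ almost surely. Indeed, the substitution $\sigma\to e^{i\alpha}\sigma$ preserves the law and turns the determinant into a polynomial in $e^{i\alpha}$ with constant term 1. Define
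$$R_S=(1-\sigma^SJ)^{-1}\Pi_S,\qquad T_S=\Pi_SJR_S=\Pi_S(J-\sigma^S)^{-1}\Pi_S .$$
The vector $x=R_Sy$ is the unique solution of the vertex conditions outside $S$ with outgoing part $\Pi_Sx=y$. Its incoming part is $T_Sy$. Since $\|\Pi_wx\|=\|\Pi_wJx\|$ for $w\notin S$, the matrix $T_S$ is unitary on $\operatorname{Ran}\Pi_S$. For $\beta=1$ it is also symmetric.

Introduce the real Euclidean space of dimension $\beta q_S$
$$\mathcal H_S=\operatorname{Ran}\Pi_S\quad(\beta=2),\qquad \mathcal H_S=\{y:\ T_Sy=\bar y\}\quad(\beta=1).$$
For $\beta=1$ the map $x\mapsto J\bar x$ preserves each vertex condition. Hence $y\in\mathcal H_S$ exactly when $R_Sy$ is fixed by this map.

Now take $S=\{v\}$ and condition on the other vertices. The following fact will be used repeatedly.

**(A)** *At fixed $k$, the eigenphases $\theta_a(k)$ of $\sigma_v(k)T_v(k)$ are those of the circular ensemble of size $q_v$. Given the eigenphases, each unit eigenvector $u_a$ is, up to a phase, uniform on the unit sphere of $\mathcal H_v$.*

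For $\beta=2$ this is invariance of Haar measure. For $\beta=1$, write $T_v=\tau^2$ with $\tau$ symmetric and unitary. Then $\tau\sigma_v\tau$ is a COE matrix. Its eigenvectors are real, uniform and independent of its eigenphases, and $\tau^{-1}\mathbb R^{q_v}=\mathcal H_v$.

The vector $x=R_vu_a$ is fixed by $e^{-i\theta_a\Pi_v}U(k)$. Differentiate this relation along an analytic branch, take the scalar product with $x$, and use $U'=\frac i2(LU+UL)$. This gives the **velocity**
$$\theta_a'(k)=\langle x,Lx\rangle\ge1.\tag{5}$$

We also need an orthogonality relation. Let $W$ be unitary and $\Pi$ an orthogonal projector. If $x$ is fixed by $e^{i\alpha\Pi}W$ and $x'$ by $e^{i\alpha'\Pi}W$, then $\langle Wx,Wx'\rangle=\langle x,x'\rangle$ gives
$$(e^{i\alpha}-e^{i\alpha'})\langle\Pi x,\Pi x'\rangle=0.\tag{6}$$

### 3.2 The law of an eigenfunction

Normalize eigenfunctions by $\langle\psi,L\psi\rangle=\operatorname{tr}L$, and define the **intensity**
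$$\rho_v=\|\Pi_v\psi\|^2/q_v=\|\Pi_vJ\psi\|^2/q_v .$$
Let $\Psi\ge0$ be a function on $\mathbb C^B$ that is unchanged by scalar multiplication. Its mean over eigenfunctions is
$$\mathbb E_*\Psi=\frac1{\bar d}\,\mathbb E\sum_{0<k_j\le1}\Psi(\psi_j).$$
By (2) and stationarity, $\mathbb E_*1=1$.

Let $\mathbb P_v$ and $\mathbb E_v$ refer to the scattering state $x=R_vu$ at $k=0$, where the other vertex matrices are random and $u$ is uniform on the unit sphere of $\mathcal H_v$.

**Lemma 1.** *Almost surely all levels are simple, no eigenfunction has a zero component, and $R_v(k)$ exists for all real $k$. Moreover,*
$$\mathbb E_*[\rho_v\Psi(\psi)]=\mathbb E_v\Psi(x).\tag{7}$$

*Proof.* Call $k$ exceptional for $v$ if $\det(1-\sigma^{\{v\}}J)=0$. These points form a discrete set that does not depend on $\sigma_v$.

Replace $\sigma_v$ by $e^{-i\alpha}\sigma_v$ with $\alpha$ uniform. The non-exceptional levels are then the solutions of $\theta_a(k)=\alpha$ modulo $2\pi$. Changing variables from $\alpha$ to $k$ and using (A) and (5), we get for the sum over these levels
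$$\mathbb E{\sum_{0<k_j\le1}}'\,\Psi(\psi_j)=\frac1{2\pi}\int_0^1\mathbb E\sum_a\theta_a'\,\Psi(R_vu_a)\,dk=\frac{q_v}{2\pi}\,\mathbb E_v[\langle x,Lx\rangle\Psi(x)].\tag{8}$$
At fixed $k$, coinciding eigenphases and zero components of $u_a$ have probability zero. The same change of variables therefore shows that almost surely every non-exceptional level is simple and has $\psi_b\ne0$ whenever $b^-=v$.

By (6), at a given $k$ only finitely many $\alpha$ admit an eigenfunction with $\Pi_v\psi\neq0$. Almost surely this happens at no exceptional point.

Every eigenfunction has $\Pi_v\psi\ne0$ for some $v$. Its level is thus non-exceptional for $v$, hence simple, and $\Pi_w\psi\ne0$ at all neighbours $w$ of $v$. By connectedness, no component of $\psi$ vanishes.

A null vector of $1-\sigma^{\{v\}}J$ would be an eigenfunction vanishing at $v$, by conservation of the norm. So there are no exceptional points. Finally $\langle x,Lx\rangle=2\pi\bar d/(q_v\rho_v)$, and (8) applied to $\rho_v\Psi$ gives (7). ∎

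In particular $\mathbb E_*\rho_v=1$.

Let $b$ enter or leave $v$, and put $X=q_v|x_b|^2$. Given $T_v$, this variable has the law of $\beta q_v(ay_1^2+(1-a)y_2^2)$ for some $a\in[\frac12,1]$, with $y$ uniform on the unit sphere of $\mathbb R^{\beta q_v}$. The variable $\sqrt{\beta q_v}\,y_1$ has a bounded density, and its even moments are at most the Gaussian ones. Therefore
$$\mathbb P_v(X\le s)\le C\sqrt s,\qquad \mathbb E_ve^{X/4}\le\sqrt2.\tag{9}$$

### 3.3 Number of levels in a short interval

The next bound adapts the argument of Combes, Germinet and Klein [23]. Write $(x)_n=x(x-1)\cdots(x-n+1)$.

**Lemma 2.** $\ \mathbb E\,(\mathcal N(I))_n\le(L_{\max}\bar d\,|I|)^n$.

*Proof.* Let $g=\bigoplus g_v$. Represent $\sigma$ as $ge^{i\alpha}$ for $\beta=2$ and as $ge^{i\alpha}g^T$ for $\beta=1$, where $\alpha$ is diagonal with independent uniform entries $\alpha_c$. Changing $\alpha_c$ multiplies $\sigma$ on the left by a phase along the column $e_c$ of $g$.

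During one turn of $\alpha_c$ at fixed $k$, the eigenphases are non-decreasing and gain $2\pi$ in total, so zero is passed once. By (2), $\mathcal N$ varies by at most 1. Its minimum $\mathcal N_c$ over $\alpha_c$ thus satisfies $\mathcal N-1\le\mathcal N_c\le\mathcal N$.

Let $\phi_j$ be the unit fixed vector of $\sigma e^{ik_jL}J$, and put $W_c=\sum_{k_j\in I}|\langle e_c,\phi_j\rangle|^2$. Then $\sum_cW_c=\mathcal N$, and
$$\frac{dk_j}{d\alpha_c}=-\frac{|\langle e_c,\phi_j\rangle|^2}{\langle\phi_j,L\phi_j\rangle}.$$
By (6), each $k$ is reached with non-zero derivative for at most one $\alpha_c$. Hence $\int_0^{2\pi}W_c\,d\alpha_c\le L_{\max}|I|$, and
$$\mathbb E(\mathcal N)_n\le\sum_c\mathbb E\,W_c(\mathcal N_c)_{n-1}\le\frac{BL_{\max}|I|}{2\pi}\,\mathbb E(\mathcal N)_{n-1}.$$
Since $B\le2\pi\bar d$, induction completes the proof. ∎

## 4. Intensities at neighbouring vertices

By (5), the velocities at $v$ are proportional to $1/\rho_v$. We must therefore show that $\rho_v$ is close to 1.

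Fix a vertex $o$ and a connected vertex set $S\ni o$, and condition on the matrices outside $S$. Put $T=T_S$, $\Pi'=\Pi_S-\Pi_o$, and
$$D=\det(1-\Pi'\sigma T)\quad\text{on }\operatorname{Ran}\Pi_S.$$
This is the zeta function of the system reduced to $S$ and opened at $o$. As in Section 3.1, it is almost surely non-zero.

### 4.1 Mean square of the zeta function

**Lemma 3.** $\ \mathbb E|D|^2\le\prod_{w\in S}(q_w+1)^2$.

*Proof.* Expansion in exterior powers gives
$$D=\sum_{\mathbf j}\pm\operatorname{tr}(Z_{\mathbf j}A_{\mathbf j}),\qquad Z_{\mathbf j}=\bigotimes_{w\in S\setminus\{o\}}\wedge^{j_w}\sigma_w,\qquad0\le j_w\le q_w .$$
Here $A_{\mathbf j}$ is a compression of an exterior power of $T$. It is a contraction, so $\|A_{\mathbf j}\|_{HS}^2\le\prod_w\binom{q_w}{j_w}$. Different terms are orthogonal, because the law of each $\sigma_w$ is invariant under multiplication by a phase.

Regard $\wedge^j\sigma_w$ as a random vector for the Hilbert–Schmidt product, and write $N=q_w$. We claim that its second-moment operator has norm at most $(j+1)/\binom Nj$.

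For $\beta=2$ the norm is $1/\binom Nj$, by Schur orthogonality.

For $\beta=1$ the vector is the image under $g_w$ of the identity tensor in $\wedge^j\mathbb C^N\otimes\wedge^j\mathbb C^N$. By Pieri's rule, this space is the sum of the irreducible representations with two columns of heights $j+i$ and $j-i$, each occurring once. The identity tensor is $O(N)$-invariant, and only diagrams with even rows contain such a vector [24, Ch. VII]. So it lies in the component $i=0$, of dimension $\binom Nj\binom{N+1}j/(j+1)$. By Schur's lemma the second-moment operator is scalar on that component. Its trace is $\binom Nj$, so its norm is $(j+1)/\binom{N+1}j$. This proves the claim.

Thus $\mathbb E|\operatorname{tr}(Z_{\mathbf j}A_{\mathbf j})|^2\le\prod_w(j_w+1)$, and summing over $\mathbf j$ gives the lemma. ∎

### 4.2 Probability of a given profile

Under $\mathbb P_o$, multiply $x$ by an independent scalar so that $\Pi_ox$ is a standard Gaussian vector of $\mathcal H_o$. Put
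$$t_w=\log\bigl(\|\Pi_wx\|^2/\beta q_w\bigr).$$
Write $b\subset S$ if both ends of $b$ lie in $S$. For a real function $s$ on $S$, define the **action**
$$\mathcal A_S(s)=\sum_{b\subset S}\log\cosh\frac{s_{b^+}-s_{b^-}}2 .$$

**Lemma 4.** *If $|s_w|\le\log q$ on $S$, then*
$$\mathbb P_o\bigl(|t_w-s_w|<1/q_w\text{ for all }w\in S\bigr)\le e^{-\mathcal A_S(s)/4}\prod_{w\in S}Cq_w^3 .$$

The gain is a sum over bonds, while the loss is only polynomial for each vertex. The proof is a Kac–Rice calculation. Related weights occur for random walks in Dirichlet environments [25] and in hyperbolic sigma models [26].

*Proof.* **Step 1: the law of the state.** The vector $y=\Pi_Sx$ lies in the space $\{y\in\mathcal H_S:\Pi'(y-\sigma Ty)=0\}$. Given $\sigma$, its density there is proportional to $e^{-\|\Pi_oy\|^2/2}$.

For $y\in\mathcal H_S$ and $w\in S\setminus\{o\}$, define $K_wy\in\mathbb R^{\beta q_w}$ by
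$$K_wy=\Pi_w(y-\sigma Ty)\quad(\beta=2),\qquad K_wy=2\operatorname{Im}(g_w^*\Pi_wy)\quad(\beta=1).$$
In both cases $\|K_wy\|=\|\Pi_w(y-\sigma Ty)\|$. Let $\gamma_\epsilon$ be the centred Gaussian density with variance $\epsilon$ in each real coordinate. We claim that, as $\epsilon\to0$, the measure
$$(2\pi)^{-\beta q_o/2}e^{-\|\Pi_oy\|^2/2}\prod_{w\in S\setminus\{o\}}\gamma_\epsilon(K_wy)\,dy\tag{10}$$
on $\mathcal H_S$ converges weakly to $|D|^{-\beta}$ times the law of $y$.

After normalization these Gaussian measures converge to that law, so only their mass needs computing. The Hermitian form
$$\|\Pi_oy\|^2+\epsilon^{-1}\|\Pi'(y-\sigma Ty)\|^2$$
on $\operatorname{Ran}\Pi_S$ has determinant $\epsilon^{q_o-q_S}|D|^2$. For $\beta=2$ this gives mass $|D|^{-2}$.

For $\beta=1$, replace the first term by $\frac12(\|\Pi_oy\|^2+\|\Pi_oTy\|^2)$. This changes nothing on $\mathcal H_S$. It also changes nothing on the kernel of the second term, so the determinant changes by a factor $1+O(\epsilon)$. The new form is invariant under the conjugation $y\mapsto\overline{Ty}$, whose fixed space is $\mathcal H_S$. Its real determinant on $\mathcal H_S$ therefore equals its complex determinant, and the mass tends to $|D|^{-1}$.

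**Step 2: averaging over the vertices.** Put $m_w=\|\Pi_wy\|^2$ and $m_w'=\|\Pi_wTy\|^2$. Let $\Omega\subset\mathcal H_S$ be the bounded open set where $\log(m_w/\beta q_w)$ and $\log(m_w'/\beta q_w)$ both differ from $s_w$ by less than $1/q_w$, for every $w\in S$. The actual state has $m_w=m'_w$, so the event in the lemma is $\{y\in\Omega\}$.

By Step 1 and Fatou's lemma, $\mathbb E_o[|D|^{-\beta}1_\Omega]$ is at most the lower limit of the averaged integral of (10) over $\Omega$.

At fixed $y$ the average factorizes over the vertices. The vector $\sigma_w\Pi_wTy$ for $\beta=2$, and $g_w^*\Pi_wy$ for $\beta=1$, is uniform on a sphere in $\mathbb C^{q_w}$. Consequently
$$\mathbb E\gamma_\epsilon(K_wy)\to\begin{cases}\Gamma(q_w)(\pi m_w)^{-q_w}\,m_w\,\delta(m_w-m_w'),&\beta=2,\\[2pt]\Gamma(q_w)\,\Gamma(q_w/2)^{-1}(4\pi m_w)^{-q_w/2},&\beta=1.\end{cases}$$
The limit may be used under the integral. Indeed, $m_w$ and $m_w'$ stay away from $0$ and $\infty$, and for $\beta=2$ the differences $m_w-m_w'$ can serve as coordinates, as shown in Step 3.

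By Stirling's formula, on $\Omega$ each factor is at most $C(2\pi e^{1+s_w})^{-\beta q_w/2}$, multiplied by $m_w\delta(m_w-m'_w)$ when $\beta=2$. The factor at $o$ in (10) obeys the same bound without the delta function, because $e^{-\rho}\le(e\rho)^{-1}$.

**Step 3: a Gaussian majorant.** Put
$$M=\sum_{w\in S}e^{-s_w}\Pi_w,\qquad H=\tfrac12(M+T^*MT).$$
On $\Omega$ we have $\langle y,Hy\rangle\le\beta q_S+2\beta|S|$. Hence
$$1_\Omega\le C^{|S|}e^{\beta q_S/2}e^{-\langle y,Hy\rangle/2}.$$
The last exponential has integral $(2\pi)^{\beta q_S/2}(\det H)^{-\beta/2}$ over $\mathcal H_S$. For $\beta=1$ this again uses invariance under conjugation. Combining the bounds,
$$\mathbb E_o[|D|^{-\beta}1_\Omega]\le C^{|S|}\Bigl(\frac{\det M}{\det H}\Bigr)^{\beta/2}\Delta.\tag{11}$$
For $\beta=1$, $\Delta=1$. For $\beta=2$ we use $m_w\le Cq_w^2$, and $\Delta$ is $\prod_wq_w^2$ times the supremum of the joint density of $(m_w-m'_w)_{w\ne o}$ under the normalized Gaussian measure.

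On the bonds $b\subset S$, the matrix $T$ acts as the reversal $J$. Thus $M$ and $H$ preserve the span of these bonds and its orthogonal complement. On the span, $H$ is diagonal with entries
$$H_{bb}=\tfrac12\bigl(e^{-s_{b^-}}+e^{-s_{b^+}}\bigr).$$
On the complement, $\det H\ge\det M$ by concavity of $\log\det$. Pairing each $b$ with $\hat b$ gives
$$\det M/\det H\le e^{-\mathcal A_S(s)}.\tag{12}$$

For $\beta=2$, the variables $|y_b|^2$ with $b\subset S$ are independent exponentials of rate at most $q$ under the Gaussian measure, and they are independent of the remaining coordinates. Choose a spanning tree of $S$ and one bond on each of its edges. Given all other variables, $(m_w-m_w')_{w\ne o}$ is an affine function of these $|S|-1$ values of $|y_b|^2$. Its matrix is the reduced incidence matrix of the tree, which has determinant $\pm1$. The joint density is therefore at most $q^{|S|-1}$, and $\Delta\le\prod_wq_w^3$.

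Finally, by the Cauchy–Schwarz inequality,
$$\mathbb P_o(y\in\Omega)^2\le\mathbb E|D|^\beta\cdot\mathbb E_o[|D|^{-\beta}1_\Omega].$$
Lemma 3, (11) and (12) give the stated bound, uniformly in the matrices outside $S$. ∎

### 4.3 Sum over connected sets

Put $\kappa=100\,q^{-1}\log q$. Call the vertex $o$ **regular** for a given vector if $\mathcal A_S(t)\le\kappa q_S$ for every connected $S\ni o$ on which $|t_w-t_o|\le\log q-1$. This property does not depend on the normalization of the vector. We show that
$$\mathbb E_*[\rho_o\,1(o\text{ is not regular})]=\mathbb P_o(o\text{ is not regular})\le C/q.\tag{13}$$

The equality is (7). By Chebyshev's inequality, $|t_o|\le1$ outside an event of probability $C/q$. It therefore suffices to consider sets on which $|t_w|\le\log q$.

Round each $t_w$ towards zero to a multiple $s_w$ of $1/q_w$. There are at most $Cq_w^2$ possible values at $w$, and rounding changes the action by at most $|S|$. By Lemma 4, a given $S$ violates regularity in this way with probability at most
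$$\prod_{w\in S}Cq_w^5e^{-\kappa q_w/4}\le e^{-\kappa q_S/8}.$$
Here we used $\kappa q_w\ge100\log q_w$.

To sum over $S$, consider site percolation with parameter $1/q$. The cluster of $o$ equals $S$ with probability at least
$$q^{-|S|}(1-1/q)^{q_S}\ge e^{-\kappa q_S/16}.$$
These probabilities add up to at most 1. Hence $\sum_Se^{-\kappa q_S/8}\le e^{-\kappa q/16}\le q^{-6}$, which proves (13).

### 4.4 Equidistribution of eigenfunctions

**Lemma 5.** *On every graph,*
$$\mathbb E_*\frac1B\sum_b\bigl(\sqrt{\rho_{b^+}}-\sqrt{\rho_{b^-}}\bigr)^2\le Cq^{-1/3}\log^2q,\tag{14}$$
$$\mathbb E_*\frac1B\sum_vq_v|\rho_v-1|\le C\eta.\tag{15}$$

*Proof.* Now let $t_w=\log\rho_w$, and put $h=\frac23\log q$. We divide the bonds into two classes.

*Bonds with $|t_{b^+}-t_{b^-}|>h$.* By reversal, it suffices to treat $\rho_{b^-}>e^h\rho_{b^+}$. The summand in (14) is then at most $\rho_{b^-}$. Put
$$X=|\psi_b|^2/\rho_{b^-},\qquad Y=|\psi_b|^2/\rho_{b^+},\qquad s=8e^{-h}\log q .$$
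Either $X\le s$, or else $Y>8\log q$ and $\rho_{b^-}\le\rho_{b^+}Y/s$. Apply (7) at $b^-$ in the first case and at $b^+$ in the second. By (9), the mean contribution of the bond is at most
$$\mathbb P_{b^-}(X\le s)+s^{-1}\mathbb E_{b^+}[Y\,1(Y>8\log q)]\le Cq^{-1/3}\log^{1/2}q .$$

*Bonds with $|t_{b^+}-t_{b^-}|\le h$.* Each such bond lies inside a connected component $S$ of one of the sets $\{w:j\le t_w<j+h+1\}$, $j\in\mathbb Z$. Each vertex belongs to at most $h+2$ of these components.

Suppose that $S$ contains a regular vertex. Then $\mathcal A_S(t)\le\kappa q_S$, because $h+1\le\log q-1$. Since $(1-e^{-|u|})^2\le C\log\cosh u$, the bonds inside $S$ contribute at most
$$Ce^{j+h+1}\kappa q_S\le Ce^h\kappa\sum_{w\in S}q_w\rho_w .$$
If $S$ contains no regular vertex, they contribute at most $2\sum_{w\in S}q_w\rho_w$.

Sum over the components, and use (13) and $\mathbb E_*\rho_w=1$. The total has mean at most $C(h+2)(e^h\kappa+q^{-1})B$. This proves (14).

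For (15), apply (3) to $f=\sqrt\rho$ and put $c=f_0^2$. The Cauchy–Schwarz inequality and (14) give
$$\mathbb E_*\sum_vq_v|\rho_v-c|\le CB\eta.\tag{16}$$

It remains to compare $c$ with 1. A quadratic form $A$ on the unit sphere of $\mathbb R^N$ has mean $\operatorname{tr}A/N$ and variance at most $2\|A\|^2/N$. Together with (7), this gives
$$\mathbb E_*\bigl|\langle\psi,\Pi_vL\psi\rangle-\rho_v\operatorname{tr}\Pi_vL\bigr|=\mathbb E_v\bigl|q_v\langle u,Lu\rangle-\operatorname{tr}\Pi_vL\bigr|\le C\sqrt{q_v}.$$
Sum over $v$, and use (16) and $\langle\psi,L\psi\rangle=\operatorname{tr}L\ge B$. We obtain $\mathbb E_*|c-1|\le C(\eta+q^{-1/2})\le C\eta$, and (15) follows. ∎

## 5. Random matrix universality

**Proof of Theorem 2.** By stationarity we may take $k=0$. By (15) there is a deterministic vertex $o$ with $\mathbb E_*|\rho_o-1|\le C\eta$. Formula (7) turns this into a bound on velocities:
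$$\mathbb E_o\Bigl|\frac{q_o\langle x,Lx\rangle}{2\pi\bar d}-1\Bigr|=\mathbb E_*\bigl[\rho_o\,|\rho_o^{-1}-1|\bigr]\le C\eta.\tag{17}$$

Let $a$ run over the analytic eigenphases of $\sigma_o(k)T_o(k)$ and all their translates by multiples of $2\pi$. Put
$$\vartheta_a(z)=\frac{q_o}{2\pi}\,\theta_a(z/\bar d),\qquad\xi_a=-\vartheta_a(0).$$
By (A), $(\xi_a)$ is a circular process of size $q_o$. By (5) and Lemma 1, each $\vartheta_a$ has exactly one zero $z_a$, and these zeros are the unfolded levels.

Consider
$$Z=\int_{-r-1}^{r+1}\sum_a1\bigl(|\vartheta_a(z)|\le r+1\bigr)\,|\vartheta_a'(z)-1|\,dz .$$
At each fixed $z$, the points $\vartheta_a(z)$ have unit mean density. Given these points, the law of each velocity is the one in (17), by (A). Therefore $\mathbb EZ\le Cr^2\eta$.

Suppose that $Z<1$ and $\min(|z_a|,|\xi_a|)\le r$. Follow the graph of $\vartheta_a$ between $(0,-\xi_a)$ and $(z_a,0)$. Along this arc $z-\vartheta_a(z)$ passes from $\xi_a$ to $z_a$, and monotonicity gives
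$$|z|+|\vartheta_a(z)|=|z-\vartheta_a(z)|.$$
Start from an end at which this quantity is at most $r$. While the arc stays in the square $[-r-1,r+1]^2$, the quantity changes by at most $Z<1$. So the arc never leaves the square.

It follows that $|z_a-\xi_a|$ is at most the contribution of $a$ to $Z$. The sum in Theorem 2 is then at most $Z$, and Markov's inequality finishes the proof. ∎

**Proof of Theorem 1.** Since $\lambda\le2$, the condition $\eta\to0$ forces $q\to\infty$. As their size grows, the circular processes converge to the bulk GOE or GUE process [18]. By Theorem 2 the unfolded spectrum has the same limit in law. Lemma 2 makes every local statistic uniformly integrable, so
$$\mathbb EF\to F_\beta .\tag{18}$$

Let $I_M$ be an interval of $M$ mean spacings, with $M$ fixed. The quantity $|\langle F\rangle_{I_M}-F_\beta|$ is itself a local statistic. Its mean therefore tends to its mean $e(M)$ in the limiting process. That process is mixing, because its determinantal or Pfaffian kernel decays at infinity [18]. The mean ergodic theorem gives $e(M)\to0$ as $M\to\infty$.

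Cut $I$ into translates of $I_M$ and a remainder. By stationarity,
$$\mathbb E|\langle F\rangle_I-F_\beta|\le e(M)+o(1)+O\bigl(M/\bar d\,|I|\bigr).$$
Take the limit along the sequence of graphs, and then let $M\to\infty$. For $I=[0,\infty)$ the average exists almost surely by Birkhoff's theorem, and Fatou's lemma gives the same bound without the last term. ∎

## 6. Non-commensurable lengths

We now return to the hypothesis of [4] and remove all randomness.

Given $G$ and an integer $m$, replace each vertex $v$ by a chain $v_1,\dots,v_m$. Attach the original edges to $v_1$, and join consecutive vertices by $q_v$ parallel edges. Attach to $v_m$ a further $q_v$ pendant edges with reflection amplitude 1 at their ends.

Each $v_l$ now has $q_v$ edges on either side. Give it the scattering matrix
$$\begin{pmatrix}0&\Phi\\ \Phi&0\end{pmatrix},\qquad\Phi_{ij}=\frac2{q_v}-\delta_{ij},$$
which is real, symmetric and orthogonal. Call the resulting graph $G^{(m)}$.

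Lengths in $[1,L_{\max}]$ are **admissible** in the following cases.

- For $\beta=1$, the lengths of all edges are linearly independent over $\mathbb Q$. The spectrum is then that of a Laplacian.
- For $\beta=2$, the two directions of each new edge receive separate lengths, and these together with the lengths of the old edges are independent over $\mathbb Q$. The first expression in (1) defines the spectrum.

**Theorem 3.** *Along any sequence of graphs $G$ with $\eta\to0$, the energy averages on $G^{(m)}$ satisfy, for every local statistic,*
$$\limsup_{m\to\infty}\ \sup_{\text{admissible lengths}}\bigl|\langle F\rangle_{[0,\infty)}-F_\beta\bigr|\longrightarrow0 .$$

*Proof.* Fix $G$. The chain at $v$ reflects waves with the matrix $g(k)\tilde g(k)^T$, where
$$g(k)=\Phi e^{ik\ell_1}\Phi e^{ik\ell_2}\cdots\Phi e^{ik\ell_m}.$$
The diagonal matrices $\ell_l$ contain the lengths of the bonds directed towards $G$. The matrix $\tilde g$ is built from the opposite bonds, so $\tilde g=g$ for $\beta=1$. The levels are those of (1) on $G$, with $\sigma_v$ replaced by $g(k)\tilde g(k)^T$.

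The statistic $F(k)$ is a continuous function of the phases $e^{ikL_b}$. As in [27], the Kronecker–Weyl theorem replaces the energy average by an average over independent uniform phases. Then $g$ becomes a product of $m$ independent factors $\Phi\Xi$, with $\Xi$ uniform on the diagonal torus.

The Kawada–Itô theorem [28] states that such products converge in law to Haar measure under two conditions. The support of a factor must generate a dense subgroup, and it must lie in no coset of a proper closed normal subgroup.

Here the closed group generated contains $\Phi$ and the torus. Its Lie algebra is invariant under the torus and contains $i\Phi\operatorname{diag}(1,0,\dots,0)\Phi$, which has no zero entry. It therefore contains every root space, and the group is $U(q_v)$. A normal subgroup with a coset containing the support contains the torus, so it is also $U(q_v)$. Thus the matrices $g\tilde g^T$ converge in law to independent COE or CUE matrices.

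We next control the dependence on $k$. If $g_l$ is the product of the first $l$ factors, then
$$-ig'g^{-1}=\sum_{l=1}^mg_l\ell_lg_l^{-1}.$$
By the convergence just proved, the correlation between the traceless parts of the terms $l$ and $l'$ tends to zero as $|l-l'|\to\infty$, uniformly in the lengths. After division by $m$, the sum is therefore equal to the mean of its lengths times the identity, up to $o(1)$ in mean square. The same holds for $\tilde g$.

Let $\tau_v\in[1,L_{\max}]$ be the mean bond length in the chain at $v$, and put $\tau=\sum_v\tau_v\Pi_v$. Integrating in $k$ gives
$$U(k+z/2m)=e^{iz\tau}U(k)+o(1)$$
in probability, locally uniformly in $z$. The matrix $U(k)$ converges in law to $\sigma J$, and $e^{iz\tau}\sigma J$ is conjugate to the matrix (1) at wave number $z$ with lengths
$$L_b'=\tfrac12(\tau_{b^-}+\tau_{b^+})\in[1,L_{\max}].$$
The mean density in the variable $z$ is $\operatorname{tr}L'/2\pi+O(1/m)$.

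Pass to any subsequence along which $\tau$ converges. The eigenphases are increasing, and strictly so in the limit, so the levels converge in law. By (2) their number in a bounded interval is bounded. Hence $\langle F\rangle_{[0,\infty)}$ tends to $\mathbb EF$ for the graph $G$ with the limiting lengths $L'$. Since (18) holds for every choice of lengths, the theorem follows. ∎

## 7. Conclusion

For quantum graphs of large degree, a gap in the classical dynamics implies universal statistics for typical vertex conditions. The proof uses two facts. The levels are the passages through zero of the eigenphases of an exact circular ensemble. The gap forces the velocities of these eigenphases to be nearly equal.

For this class of systems, the universal limit obtained heuristically in [4] becomes a theorem. It extends to all correlation functions, to the spacing distribution and to time-reversal invariant dynamics. For the graphs of Section 6, non-commensurability of the lengths is the only genericity assumption.

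Several questions are not settled here. At fixed degree, Theorem 2 gives an error that is uniform in the size but does not tend to zero. The exponent in (4) is unlikely to be optimal, and Theorem 3 gives no rate in $m$. We bound the deviation from the circular ensembles, but do not derive its conjectured expression through the classical zeta function [4, 5]. Kirchhoff vertex conditions, the symplectic class and smooth Hamiltonian flows are not covered.
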